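\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\HH}{\mathcal H}
\newcommand{\BH}{\mathcal{B(H)}}
\newcommand{\KH}{\mathcal{K(H)}}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Answers to Olsen's questions on compact perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $T$ be an operator on a separable Hilbert space and let $p$ be a polynomial. We prove that there is a compact operator $K$ with
$$\|p(T+K)\|=\|p(T)\|_e.$$
This answers a question of C. Olsen. The same $K$ can be made to work for any finite set of further polynomials $p_i$ for which the essential spectral radius of $p_i(T)$ is smaller than its essential norm.

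Olsen also asked whether one $K$ can work for all polynomials. We show that it cannot: for a suitable Toeplitz operator there is no common $K$ even for two polynomials, of degrees $3$ and $4$.
\end{abstract}

\section{Introduction}

Let $\HH$ be a separable infinite-dimensional Hilbert space and $Q(\HH)=\BH/\KH$ the Calkin algebra. We write $\dot T$ for the class of an operator $T$ in $Q(\HH)$ and $r(\cdot)$ for the spectral radius, and we put $\|T\|_e=\|\dot T\|$ and $r_e(T)=r(\dot T)$. In \cite{Olsen77} C. Olsen raised two questions:

\medskip

{\it Is there, for each operator $T$ and each polynomial $p$, a compact operator $K$ such that $\|p(T+K)\|=\|p(T)\|_e$? Can $K$ be taken independent of $p$?}

\medskip

As far as we know, both have remained open. The main earlier results are as follows (see \cite[Section 1]{LS} for more).

\medskip

1) The first question has a positive answer when $p(T)$ is compact \cite{Olsen71}. Both have positive answers for several classes of operators, including essentially normal and subnormal ones \cite{OP}, \cite{Olsen77}.

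2) The first question has a positive answer for monomials. If $r_e(T)>0$, then one $K$ works for all monomials \cite{AP}, \cite{Muller10}, \cite{Muller14}.

3) Loring and Shulman \cite{LS} deduced from their generalized spectral radius formula that the infimum of $\|p(T+K)\|$ is always $\|p(T)\|_e$. They also found a common $K$ for $p_1,\dots,p_n$ whenever
\begin{equation}\label{generic}
r_e(p_i(T))<\|p_i(T)\|_e
\end{equation}
for every $i$, and they showed that this condition holds on a dense open set of operators.

4) Smith and Ward \cite{SW} showed that the analogue of the second question fails for an ideal in an algebra of block-diagonal operators. In their example every finite subset of the offending family of polynomials does have a common perturbation.

\medskip

Here we settle both questions. We prove (Theorem \ref{main}) that a common $K$ for $p_1,\dots,p_n$ exists as soon as (\ref{generic}) holds for all indices but one. For $n=1$ there is no hypothesis left, so the first question has a positive answer for every $T$ and every $p$. We then show (Theorem \ref{counter}) that two exceptional indices cannot be allowed: for
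$$p_1(z)=z^3,\qquad p_2(z)=z^3+\tfrac12 z(z^3-1)$$
there is an operator with no common $K$. So the second question has a negative answer.

When $r_e(p(T))=\|p(T)\|_e=1$, a similarity cannot move $p(\dot T)$ into the open unit ball. We move $\dot T$ itself, along a path on which $\|p(\cdot)\|<1$ except at the initial point. Section 2 shows that such a path yields the required lift, and Section 3 constructs it. The difficulty lies at the critical points of $p$ on the lemniscate $|p|=1$. At such a point either a first-order perturbation suffices, or Voiculescu's theorem provides an auxiliary summand to which $\dot T$ can be coupled. Sections 4 and 5 contain the answers to the two questions.

Several ingredients are borrowed. The changes of norm in Lemmas \ref{vlemma} and \ref{several} are those of Rota, in the form for commuting elements given in \cite{LS}. Following a homotopy with a quasicentral approximate unit, as in Theorem \ref{lift}, is a known technique; compare the homotopy lifting theorems of \cite{CS} and \cite{Shulman}. Lemma \ref{degeneration} belongs to the theory of closures of similarity orbits \cite{Herrero}; we prove it because we need a continuous path. The obstruction in Section 5 is the index obstruction of \cite{BDF}. The device of storing a unitary in an entry of a single matrix generator is used for the related Smith--Ward problem in \cite{Scherer}.

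\section{Lifting along a path}

All paths are norm continuous and all representations are unital. We use the following four results. Theorem numbers in \cite{LS} refer to the arXiv version.

\medskip

(F1) \cite[Theorem 1]{LS} If $S_1,\dots,S_n\in\BH$ commute and $r(S_i)<\|S_i\|_e$ for all $i$, then there is an invertible $W\in 1+\KH$ with $\|WS_iW^{-1}\|=\|S_i\|_e$ for all $i$.

(F2) \cite[Theorem 15]{LS} For each $T$ there are compact operators $K_m$ such that $\|p(T+K_m)\|\to\|p(T)\|_e$ for every polynomial $p$.

(F3) \cite{Olsen71} If $p(T)$ is compact, then $p(T+K)=0$ for some compact $K$.

(F4) \cite{Voiculescu} If $\pi$ is a representation of $C^*(1,\dot T)$ on a separable Hilbert space, then $T\oplus\pi(\dot T)$ is unitarily equivalent to a compact perturbation of $T$.

\begin{theorem}\label{lift}
Let $p_1,\dots,p_n$ be polynomials and let $x_\tau$, $0\le\tau\le1$, be a path in $Q(\HH)$ with $\|p_i(x_\tau)\|<1$ for all $i$ and all $\tau>0$. Then $x_0$ has a lift $X\in\BH$ with $\|p_i(X)\|\le1$ for all $i$.
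\end{theorem}

\begin{proof}
Call a lift $S$ \emph{good} if $\|p_i(S)\|<1$ for all $i$. Let $0<\tau'<\tau$, let $S$ be a good lift of $x_\tau$, and suppose that $\|x_\sigma-x_\tau\|<\delta$ for $\sigma\in[\tau',\tau]$. We claim that $x_{\tau'}$ has a good lift $S'$ with $\|S'-S\|<\delta$.

The inequalities $\|p_i(x)\|<1$ and $\|x-x_\tau\|<\delta$ define an open subset of $Q(\HH)$, inside which $x_\tau$ can be joined to $x_{\tau'}$ by a polygon. Let $S_0=S,S_1,\dots,S_N$ be lifts of its vertices. Let $f_0,\dots,f_N$ be the piecewise linear functions on $[0,1]$ determined by $f_j(1-l/N)=\delta_{jl}$. Take an approximate unit $0\le u_m\le1$ of $\KH$ that is quasicentral for the algebra $\mathcal D$ generated by $1$, $\KH$ and the $S_j$, $S_j^*$ (see \cite{AP}, \cite{Arveson}). Put
$$S^{(m)}=\sum_{j=0}^N f_j(u_m)S_j.$$
Each $S^{(m)}$ is a lift of $x_{\tau'}$.

In $\ell^\infty(\BH)/c_0(\BH)$ the class $u$ of $(u_m)$ commutes with $\mathcal D$, and $(1-u)\KH=0$. In an irreducible representation of $C^*(u,\mathcal D)$ the element $u$ is a scalar $\theta\in[0,1]$. If $\theta=1$, then $(S^{(m)})$ and $S$ have the same image. If $\theta<1$, then the representation kills $\KH$, and $(S^{(m)})$ has the same image as a point of the polygon. Hence
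$$\limsup_m\|p_i(S^{(m)})\|<1,\qquad \limsup_m\|S^{(m)}-S\|<\delta,$$
which proves the claim.

Now choose $\tau_m\downarrow0$ such that $\|x_\sigma-x_0\|<2^{-m}$ for $\sigma\le\tau_m$. By (F2), $x_{\tau_1}$ has a good lift. The claim then gives a Cauchy sequence of good lifts of the elements $x_{\tau_m}$, and we take $X$ to be its limit.
\end{proof}

\section{A deformation theorem}

\begin{theorem}\label{deform}
Let $p$ be a non-constant polynomial and let $t\in Q(\HH)$ satisfy $\|p(t)\|=1$. Then there is a path $x_\tau$, $0\le\tau\le1$, in $Q(\HH)$ such that $x_0=t$ and $\|p(x_\tau)\|<1$ for all $\tau>0$.
\end{theorem}

The proof needs several lemmas. Throughout this section $d=\deg p$, $a=p(t)$ and $\mathcal A=C^*(1,t)$. We write
$$Dp(x)\xi=\frac{d}{ds}\,p(x+s\xi)\Big|_{s=0}.$$
This equals $p'(x)\xi$ when $\xi$ commutes with $x$.

To a point $\lambda$ with $|p(\lambda)|=1$ we attach the number $\omega=p(\lambda)$ and the factorization
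$$b(z):=1-\bar\omega p(z)=y(z)q(z),\qquad y(z)=(z-\lambda)^k,\quad q(\lambda)\ne0.$$
Near $\lambda$ there is a holomorphic coordinate $u$ with $u^k=b$. Its inverse $h$ is defined on a disc $|u|<r_0$, and
\begin{equation}\label{h}
h(0)=\lambda,\qquad p(h(u))=\omega(1-u^k).
\end{equation}
When several points occur at once, we add the subscript $\lambda$ to these and all later objects.

\subsection{Singular points}

Let $\pi$ be a representation of $\mathcal A$ on a separable space such that $B=\pi(t)$ satisfies $p(B)=\omega$. The Riesz idempotent $E$ of $B$ at $\lambda$ has range $\mathcal L=\ker(B-\lambda)^k$. Let $n$ be the restriction of $B-\lambda$ to $\mathcal L$, so that $n^k=0$. We call $\lambda$ \emph{singular} if, for at least one such $\pi$,
\begin{equation}\label{singular}
\ker n^{k-1}\ne\overline{\ran n}.
\end{equation}
This forces $k\ge2$, so the set $\mathcal S$ of singular points consists of critical points of $p$ and is finite.

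\begin{lemma}\label{regular}
If $\lambda$ is not singular and $\pi$ is as above, then $E=Dp(B)\xi$ for some $\xi\in\pi(\mathcal A)''$.
\end{lemma}

\begin{proof}
We may assume $E\neq0$. The range projection $P$ of the idempotent $E$ lies in $\pi(\mathcal A)$, and we regard $n$ as an element of $P\pi(\mathcal A)P$. The element
$$H=nn^*+(n^{k-1})^*n^{k-1}$$
is invertible in this corner. Otherwise some state of $\pi(\mathcal A)$ would be $1$ at $P$ and $0$ at $H$, and its GNS representation would satisfy (\ref{singular}).

Let $\eta\in\ker n^{k-1}$ and write $\eta=H\eta'$. Then $n^{k-1}(n^{k-1})^*n^{k-1}\eta'=0$, so $n^{k-1}\eta'=0$ and $\eta=nn^*\eta'$. Thus $\ker n^{k-1}=\ran n$. It follows that, for $\mathcal N=\mathcal L\ominus\ker n^{k-1}$, the map
$$\mathcal N^k\to\mathcal L,\qquad(\eta_0,\dots,\eta_{k-1})\mapsto\sum_i n^i\eta_i,$$
is bijective. Define $W$ on $\mathcal L$ by $W(\sum n^i\eta_i)=\eta_{k-1}$. Then $W$ is bounded and $\sum_{i=0}^{k-1}n^iWn^{k-1-i}=1_{\mathcal L}$.

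The operator $\xi=-\bar\omega\,W(q(B)|_{\mathcal L})^{-1}E$ commutes with every unitary in $\pi(\mathcal A)'$, so it lies in $\pi(\mathcal A)''$. Since $p=\omega(1-yq)$, the product rule gives
$$Dp(B)\xi=-\omega\big[(Dy(B)\xi)\,q(B)+y(B)\,Dq(B)\xi\big].$$
The second term vanishes, because $Dq(B)\xi$ has range in $\mathcal L$. The first term gives $E$.
\end{proof}

For each $\lambda\in\mathcal S$ fix a polynomial $e_\lambda$ that is congruent to $1$ modulo $(z-\lambda)^d$, and to $0$ modulo $(z-\mu)^d$ for every $\mu\neq\lambda$ such that $p(\mu)$ is a critical value of $p$. Put
$$G=\sum_{\lambda\in\mathcal S}\omega_\lambda e_\lambda(t).$$

\begin{lemma}\label{first}
There are $\xi\in\mathcal A$ and $c>0$ such that for all small $s\ge0$
$$\|a-sG+s\,Dp(t)\xi\|\le1-cs.$$
\end{lemma}

\begin{proof}
By convexity of the norm, it suffices to show that the convex set
$$\{a-sG+Dp(t)\xi:\ s\ge0,\ \xi\in\mathcal A\}$$
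meets the open unit ball. Suppose it does not. By the Hahn--Banach theorem there is a functional $f$ of norm one on $\mathcal A$ with
\begin{equation}\label{functional}
f(a)=1,\qquad f(Dp(t)\xi)=0\ \text{ for all }\xi\in\mathcal A,\qquad \re f(G)\le0.
\end{equation}
Write $f(x)=\langle\pi(x)\Omega,\Omega'\rangle$ with unit vectors $\Omega,\Omega'$, where $\Omega$ is cyclic. Put $B=\pi(t)$ and $A=\pi(a)$. Since $\|A\|\le1$, we have $A\Omega=\Omega'$ and $A^*\Omega'=\Omega$.

We first show that $A$ is a central unitary. The identity $Dp(t)(xt-tx)=xa-ax$ gives $f(xa)=f(ax)$, that is,
$$\langle\pi(x)A\Omega,A\Omega\rangle=\langle\pi(x)\Omega,\Omega\rangle\qquad(x\in\mathcal A).$$
So $V\pi(x)\Omega=\pi(x)A\Omega$ defines an isometry $V\in\pi(\mathcal A)'$. Its range is invariant under $\pi(\mathcal A)$ and contains $VA^*\Omega=\Omega$, so $V$ is unitary. The contraction $V^*A$ and its adjoint have the same space of fixed vectors, and this space contains $\Omega$. It is invariant under $B$, which commutes with $V^*A$, and under $B^*$, which commutes with the adjoint. Hence it is the whole space, and $A=V$.

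Extend $f$ to $\mathcal M=\pi(\mathcal A)''$ by the same formula. By weak continuity it vanishes on $Dp(B)\mathcal M$. Let $\chi$ be the monic polynomial whose zeros are the critical values of $p$. Then $\chi\circ p=p'\chi_1$ for a polynomial $\chi_1$. The operator $\xi=\chi_1(B)\chi(A)^*A$ commutes with $B$, so
$$0=f(Dp(B)\xi)=f(\chi(A)\chi(A)^*A)=\|\chi(A)\Omega\|^2.$$
Therefore $\chi(A)=0$. The spectral projections of $A$ thus split $\pi$ into finitely many summands, in each of which $A$ is a critical value $\omega$ of modulus one. In such a summand $A-\pi(G)$ is $\omega$ times the sum of the Riesz idempotents of $B$ at the non-singular roots of $p(z)=\omega$. By Lemma \ref{regular}, $A-\pi(G)\in Dp(B)\mathcal M$. Hence $f(G)=f(a)=1$, contrary to (\ref{functional}).
\end{proof}

\subsection{The auxiliary summand}

We say that $B$ is a \emph{degeneration} of $B_1$ if $B=\lim_{\tau\to0}\Sigma_\tau B_1\Sigma_\tau^{-1}$ for a path of invertible operators $\Sigma_\tau$, $0<\tau\le1$. This relation respects finite direct sums. It is also transitive, since the second of two paths can be reparametrized to converge as fast as we wish. Let $J_m$ denote the nilpotent Jordan block of size $m$.

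\begin{lemma}\label{degeneration}
Let $\lambda\in\mathcal S$. There are a representation $\pi$ of $\mathcal A$ on a separable space and an operator $B'$ with $p(B')=\omega$ such that $\pi(t)$ is a degeneration of $\lambda1_{\C^{k-1}}\oplus B'$.
\end{lemma}

\begin{proof}
Take a representation satisfying (\ref{singular}). Then $B$ is similar to $(\lambda+n)\oplus B''$ with $p(B'')=\omega$. So it suffices to show that a finite multiple of $n$ is a degeneration of $0_{\C^{k-1}}\oplus n'$ with $(n')^k=0$.

Put $\mathcal L_j=\ker n^j\ominus\ker n^{j-1}$ for $1\le j\le k$. With respect to these spaces $n$ is strictly upper triangular, and its superdiagonal entries $n_j:\mathcal L_{j+1}\to\mathcal L_j$ are injective. Write $n_j=U_j|n_j|$, where $U_j$ is an isometry, and put
$$\mathcal N_j=\mathcal L_j\ominus U_j\mathcal L_{j+1}\quad(j<k),\qquad\mathcal N_k=\mathcal L_k.$$
If $\mathcal N_j=0$ for all $j<k$, then induction on $j$ gives $\ker n^j\subseteq\overline{\ran n}$ for all $j<k$, contrary to (\ref{singular}). So $\mathcal N_m\ne0$ for some $m<k$.

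Let $n(\tau)$ be obtained from $n$ by replacing each $n_j$ with $U_j(|n_j|+\tau)$. For $\tau>0$ this entry maps $\mathcal L_{j+1}$ bijectively onto $\mathcal L_j\ominus\mathcal N_j$. Consider the map
$$\Phi_\tau:(\eta_{ji})_{0\le i<j\le k}\mapsto\sum n(\tau)^i\eta_{ji},\qquad\eta_{ji}\in\mathcal N_j.$$
If the variables are grouped according to $l=j-i$, then $\Phi_\tau$ is triangular. Its diagonal blocks $\bigoplus_{j\ge l}\mathcal N_j\to\mathcal L_l$ are bijective, by downward induction on $l$. So $\Phi_\tau$ is invertible. As $n(\tau)^j\mathcal N_j=0$, we have
$$n(\tau)=\Phi_\tau\Big(\bigoplus_{j\le k}J_j\otimes1_{\mathcal N_j}\Big)\Phi_\tau^{-1}.$$
Thus $n$ is a degeneration of a sum of Jordan blocks of sizes at most $k$, one of which is $J_m$.

Next, $J_m^{\oplus m}$ is a degeneration of $J_1\oplus J_{m+1}^{\oplus(m-1)}$. Indeed, let $C_\tau$ be the block companion matrix of the monic matrix polynomial
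$$\Theta_\tau(z)=\sum_{j=0}^{m-1}z^{m-j}(\tau J_m)^j.$$
Then $C_0$ is similar to $J_m^{\oplus m}$. For $\tau>0$ the matrix $C_\tau$ is conjugate to $C_1$ by a diagonal matrix of powers of $\tau$. Since $(z-J_m)\Theta_1(z)=z^{m+1}$, the invariant factors of $\Theta_1$ are $z,z^{m+1},\dots,z^{m+1}$. So $C_1$ is similar to $J_1\oplus J_{m+1}^{\oplus(m-1)}$.

As $m+1\le k$, taking $m(k-1)$ copies of $n$ finishes the proof.
\end{proof}

\begin{lemma}\label{roots}
Let $|\omega|=1$ and $p(B')=\omega$. There are $\delta_0\in(0,1)$ and a norm continuous map $A\mapsto B'[A]$, defined for $A\in\BH$ with $\|A-(1-\delta_0)\omega\|\le\delta_0$, such that
$$p(B'[A])=A\otimes1.$$
Moreover $\|B'[A]-1\otimes B'\|\to0$ as $\delta\to0$, uniformly over all $A$ with $\|A-(1-\delta)\omega\|\le\delta$.
\end{lemma}

\begin{proof}
Apply (\ref{h}) at each root of $p(z)=\omega$. For small $\delta_0$, this shows that the roots of $p(z)=w$ are given by functions $z_1(w),\dots,z_d(w)$ that are continuous on the disc $|w-(1-\delta_0)\omega|\le\delta_0$ and holomorphic inside it. By von Neumann's inequality, $z_j(A)$ is defined and depends continuously on $A$.

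Let $\mathcal F_j=\ker\prod_{i\le j}(B'-z_i(\omega))$, let $P_j$ be the projection onto $\mathcal F_j\ominus\mathcal F_{j-1}$, and put
$$B'[A]=1\otimes B'+\sum_{j=1}^d\big(z_j(A)-z_j(\omega)\big)\otimes P_j.$$
The operators $B'[A]-z_j(A)\otimes1$ commute with each other, and the $j$-th of them maps $\HH\otimes\mathcal F_j$ into $\HH\otimes\mathcal F_{j-1}$. So their product is zero, which means that $p(B'[A])=A\otimes1$. The last assertion follows from von Neumann's inequality for the disc of radius $\delta$.
\end{proof}

\subsection{Coupling at a singular point}

Let $L=\{z:|p(z)|\le1\}$, and let $\mathcal O$ be the algebra of functions holomorphic near $L$. The set $L$ contains the spectrum of $t$ and has connected complement. Hence for $f\in\mathcal O$ the element $f(t)$ lies in the closed commutative algebra $\mathcal P$ generated by $1$ and $t$.

Fix $\lambda\in\mathcal S$. The next lemma replaces the local coordinate $u$ by a function that is defined on all of $L$ and is small there.

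\begin{lemma}\label{vlemma}
For $C\ge1$ there are $v=v_C\in\mathcal O$ and an invertible $R=R_C\in\mathcal A$ with the following properties, where $\beta=v^k$.
\begin{itemize}
\item[(i)] $|v|\le C^{-1/k}$ on $L$, the only zero of $v$ in $L$ is $\lambda$, and $v=u(1+O(y))$ near $\lambda$.
\item[(ii)] $\|Rv(t)R^{-1}\|\le C^{-1/k}$ and $\|1-2C\,R\beta(t)R^{-1}\|\le1$.
\end{itemize}
Both $v$ and $R$ depend continuously on $C$. For $C$ in a compact interval, the functions $v_C$ are holomorphic on a common neighborhood of $L$.
\end{lemma}

\begin{proof}
Choose polynomials with $\varphi q+\psi y=1$. In the next computation all polynomials are evaluated either at $t$ or at a point of $L$. In both cases $\re b\ge0$, and $Z_0=q^*q+y^*y$ is bounded below by a fixed positive constant. Since
$$\varphi^*Z_0y=b+y^*(\varphi^*y-\psi^*q)y,$$
there is a constant $C_0$ such that $\re(\varphi^*Z_0y)\ge-C_0\,y^*Z_0y$. Replacing $\varphi$ by $\varphi+C_0y$ and $\psi$ by $\psi-C_0q$, we may assume that
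\begin{equation}\label{accretive}
\re(\varphi^*Z_0y)\ge0.
\end{equation}

At points of $L\setminus\{\lambda\}$ this says that $\re(\varphi/y)\ge0$. Also $\varphi(\lambda)\ne0$. So
$$\beta=\beta_C=\frac{y}{\varphi+Cy}$$
belongs to $\mathcal O$, and $\re\beta\ge0$ and $|\beta|\le1/C$ on $L$. The function $1/\beta-1/b=C-\psi/q$ is holomorphic at $\lambda$, so $\beta=b(1+O(y))$ near $\lambda$.

The set $L$ has arbitrarily small neighborhoods whose components are simply connected. So we can define $v_1=(z-\lambda)(\varphi+y)^{-1/k}$, choosing the branch with $v_1'(\lambda)=u'(\lambda)$. Put
$$v_C=v_1\big(1+(C-1)\beta_1\big)^{-1/k},$$
with the principal branch. Then $v_C^k=\beta_C$, and (i) holds.

Now evaluate at $t$. By (\ref{accretive}), $\re\big((\varphi+Cy)^*Z_0y\big)\ge C\,y^*Z_0y$. Hence $\re(Z_0\beta)\ge C\beta^*Z_0\beta$, or equivalently
\begin{equation}\label{contr}
(1-2C\beta)^*Z_0(1-2C\beta)\le Z_0.
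\end{equation}
In particular $C^2\beta^*Z_0\beta\le Z_0$. Put
$$Z=\sum_{j=0}^{k-1}C^{2j/k}(v^j)^*Z_0v^j.$$
Since $v$ commutes with $\beta$, inequality (\ref{contr}) holds for $Z$ in place of $Z_0$. Also
$$v^*Zv=C^{-2/k}(Z-Z_0+C^2\beta^*Z_0\beta)\le C^{-2/k}Z.$$
So $R=Z^{1/2}$ satisfies (ii).
\end{proof}

From now on $C$ is so large that $C^{-1/k}<r_0/2$, and we write $v,\beta$ also for $v(t),\beta(t)$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to norms as $s\downarrow0$. All such estimates below are uniform for $C$ in compact intervals. By (i), a function in $\mathcal O$ that vanishes to order at least $k$ at $\lambda$ is divisible by $\beta$ in $\mathcal O$.

For small $s>0$ put $\rho=s^{1-1/(2d)}$. By (ii), $R\beta R^{-1}$ has nonnegative real part, so $(\beta+\rho)^{-1}=O(1/\rho)$. Define elements of $\mathcal P$ by
\begin{gather*}
g=\rho(\beta+\rho)^{-1},\qquad \nu=(\beta+\rho)^{-1}(1+g+\dots+g^{k-1}),\\
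\theta=(1+s\nu)^{1/k}-1,\qquad\gamma=s^{1/k}g.
\end{gather*}
Then $g=O(1)$, $\beta g=O(\rho)$ and $\beta\nu=1-g^k$. Also $s\nu=O(s/\rho)=o(1)$, so $\theta$ is given by the binomial series. Since $s^{1/k}\rho=o(s)$, we obtain
\begin{equation}\label{small}
\theta=o(1),\quad\gamma=o(1),\quad\beta\theta=O(s),\quad\beta\gamma=o(s),
\end{equation}
and
\begin{equation}\label{theta}
k\theta\beta=s(1-g^k)+o(s),\qquad\theta^2\beta=o(s).
\end{equation}

Index the rows and columns of $k\times k$ matrices by $0,\dots,k-1$. Let $\zeta=e^{2\pi i/k}$, let $\Lambda=\diag(1,\zeta,\dots,\zeta^{k-1})$, and let $\Pi$ be the cyclic permutation matrix with $\Lambda\Pi=\zeta\Pi\Lambda$. In $M_k(\mathcal P)$ put
$$V_0=v\Lambda,\qquad V_1=(1+\theta)v\Lambda,\qquad V=V_1+\gamma\Pi.$$
The commutation relation and the $q$-binomial theorem give
\begin{equation}\label{power}
V_1^k=\beta+s(1-g^k),\qquad V^k=V_1^k+\gamma^k=\beta+s.
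\end{equation}
Finally, put
$$X_0=\diag\big(t,h(\zeta v),\dots,h(\zeta^{k-1}v)\big),\qquad\Gamma=h(V)-h(V_0).$$
The elements $\theta$ and $\gamma$ are central in $M_k(\mathcal P)$. So the Cauchy integral for $h$ and the resolvent identity show that
\begin{equation}\label{Gamma}
h(V)-h(V_1)=\gamma\,O(1),\qquad\Gamma=\theta\,O(1)+\gamma\,O(1).
\end{equation}

\begin{lemma}\label{coupling}
There is $\eta\in\mathcal O$, depending continuously on $C$ and not depending on $s$, such that
$$p(X_0+\Gamma)-p(X_0)=s\,\diag\big(p'(t)\eta(t)-\omega e_\lambda(t),\,-\omega,\dots,-\omega\big)+o(s).$$
\end{lemma}

\begin{proof}
Put $\Delta=t-h(v)$ and let $E_{00}$ be the first matrix unit. Then $X_0+\Gamma=h(V)+\Delta E_{00}$, and $\Delta\in\beta\mathcal P$ by Lemma \ref{vlemma}(i). Expand $p(X_0+\Gamma)$ around $h(V_1)$ in the two increments $h(V)-h(V_1)$ and $\Delta E_{00}$. By (\ref{Gamma}) and (\ref{small}), the terms containing both increments are $\gamma\Delta\,O(1)=o(s)$. Therefore, by (\ref{h}) and (\ref{power}),
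\begin{align*}
p(X_0+\Gamma)&=p\big(h(V_1)+\Delta E_{00}\big)+p(h(V))-p(h(V_1))+o(s)\\
&=p\big(h(V_1)+\Delta E_{00}\big)-\omega sg^k+o(s).
\end{align*}
Apart from the error term, the last line is a diagonal matrix. Its entries other than the first are $\omega(1-\beta-s)$, while those of $p(X_0)$ are $\omega(1-\beta)$. This agrees with the statement.

The first entry is $\Psi(t,\theta)-\omega sg^k$, where
$$\Psi(z,\vartheta)=p\big(z+h((1+\vartheta)v(z))-h(v(z))\big)$$
is holomorphic for $z$ near $L$ and $|\vartheta|<1/2$. At $z=\lambda$ the argument of $p$ equals $\lambda$. So for every $\vartheta$ the function $\Psi(z,\vartheta)-p(z)$ vanishes to order at least $k$ at $\lambda$. Taylor expansion in $\vartheta$ gives
$$\Psi=p+k\vartheta\beta F+\vartheta^2\beta\Psi_2,\qquad F=\frac{p'\cdot h'(v)}{k\,v^{k-1}}\in\mathcal O,$$
with $\Psi_2$ holomorphic. Differentiating (\ref{h}), we find that near $\lambda$
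$$F=-\omega\Big(\frac uv\Big)^{k-1}\frac{h'(v)}{h'(u)}=-\omega+O(y).$$
So $F+\omega\in\beta\mathcal O$, and hence $g\,(F(t)+\omega)=O(\rho)$. By (\ref{theta}), the first entry is
$$a+s(1-g^k)F(t)-\omega sg^k+o(s)=a+sF(t)+o(s).$$

It remains to see that $\eta=(F+\omega e_\lambda)/p'$ belongs to $\mathcal O$. At $\lambda$ the numerator vanishes to order at least $k$, and $p'$ to order $k-1$. At any other critical point in $L$, both $F$ and $e_\lambda$ are divisible by $p'$.
\end{proof}

\medskip

\noindent{\it Proof of Theorem \ref{deform}}. We carry out the construction above at all $\lambda\in\mathcal S$, with the same $C$ and $s$.

\smallskip

\emph{Step 1: all couplings at once.} Consider matrices over $\mathcal A$ indexed by $0$ and by the pairs $(\lambda,j)$ with $\lambda\in\mathcal S$ and $1\le j<k_\lambda$. Let $X_0$ now denote the diagonal matrix with entries $t$ and $h_\lambda(\zeta_\lambda^jv_\lambda)$. Place $\Gamma_\lambda$ in the rows and columns $0,(\lambda,1),\dots,(\lambda,k_\lambda-1)$. With $\xi$ from Lemma \ref{first}, put
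$$X(C,s)=X_0+\sum_\lambda\Gamma_\lambda+s\Big(\xi-\sum_\lambda\eta_\lambda(t)\Big)E_{00},\qquad X(C,0)=X_0.$$

If $\lambda\ne\mu$, then $y_\lambda$ and $y_\mu$ are coprime, so $1=f_1\beta_\lambda+f_2\beta_\mu$ with $f_1,f_2\in\mathcal O$. By (\ref{small}), the product of $\theta_\lambda$ or $\gamma_\lambda$ with $\theta_\mu$ or $\gamma_\mu$ is therefore $o(s)$. By (\ref{Gamma}), every term in the expansion of $p(X(C,s))$ that contains both $\Gamma_\lambda$ and $\Gamma_\mu$ is $o(s)$. Since $\Gamma_\lambda=o(1)$, the last summand of $X(C,s)$ contributes
$$s\Big(Dp(t)\xi-\sum_\lambda p'(t)\eta_\lambda(t)\Big)E_{00}+o(s).$$
Put $a_s=a-sG+s\,Dp(t)\xi$. Lemma \ref{coupling} now gives
\begin{equation}\label{pX}
p(X(C,s))=a_s\oplus\bigoplus_\lambda\omega_\lambda(1-s-\beta_\lambda)\otimes1_{\C^{k_\lambda-1}}+o(s).
\end{equation}

Let $\widehat X(C,s)$ be the conjugate of $X(C,s)$ by $1\oplus\bigoplus_\lambda R_\lambda\otimes1_{\C^{k_\lambda-1}}$. It satisfies (\ref{pX}) with $R_\lambda\beta_\lambda R_\lambda^{-1}$ in place of $\beta_\lambda$. By Lemma \ref{vlemma}(ii) and the power series of $h_\lambda$,
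\begin{equation}\label{limit}
\widehat X(C,0)\to t\oplus\bigoplus_\lambda\lambda1\otimes1_{\C^{k_\lambda-1}}\qquad(C\to\infty).
\end{equation}

\smallskip

\emph{Step 2: completing the auxiliary summands.} For each $\lambda$ take $\pi_\lambda$ and $B'_\lambda$ from Lemma \ref{degeneration}. Let $\mathcal K_\lambda$ be the space of $B'_\lambda$, and let $\Sigma_{\lambda,\tau}$ be the path of similarities given by that lemma.

Lift the contraction $1-2CR_\lambda\beta_\lambda R_\lambda^{-1}$ to a contraction $M_\lambda\in\BH$ depending continuously on $C$. To do so, take any continuous lift $M$ and replace it by $M(\max\{1,|M|\})^{-1}$. The operator
$$A_\lambda=\omega_\lambda\Big(1-s-\frac{1-M_\lambda}{2C}\Big)$$
is a lift of $\omega_\lambda(1-s-R_\lambda\beta_\lambda R_\lambda^{-1})$. For $\delta=s+1/(2C)\le1$ it satisfies
$$\|A_\lambda\|\le1-s,\qquad\|A_\lambda-(1-\delta)\omega_\lambda\|\le\delta.$$
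So Lemma \ref{roots} applies for large $C$ and small $s$.

From here on we work in the Calkin algebra of
$$\HH\oplus\bigoplus_\lambda\HH\otimes(\C^{k_\lambda-1}\oplus\mathcal K_\lambda),$$
and we use the same symbol for an operator and its class. Put
$$Y(C,s)=\widehat X(C,s)\oplus\bigoplus_\lambda B'_\lambda[A_\lambda].$$
This is continuous in $(C,s)$ for $s>0$, and $Y(C,s)=Y(C,0)+o(1)$. By (\ref{pX}) and Lemma \ref{roots},
\begin{equation}\label{pY}
p(Y(C,s))=a_s\oplus\bigoplus_\lambda A_\lambda\otimes1_{\C^{k_\lambda-1}\oplus\mathcal K_\lambda}+o(s).
\end{equation}
By (\ref{limit}) and Lemma \ref{roots}, as $C\to\infty$,
$$Y(C,0)\to Y_\infty:=t\oplus\bigoplus_\lambda1_\HH\otimes(\lambda1_{\C^{k_\lambda-1}}\oplus B'_\lambda).$$

\smallskip

\emph{Step 3: the path.} Put
$$S_\tau=1\oplus\bigoplus_\lambda1_\HH\otimes\Sigma_{\lambda,\tau},\qquad\kappa_\tau=\|S_\tau\|\,\|S_\tau^{-1}\|.$$
Conjugation by $S_\tau$ carries each $A_\lambda\otimes1$ in (\ref{pY}) to $A_\lambda\otimes1$. Hence, by Lemma \ref{first},
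\begin{equation}\label{gain}
\|p(S_\tau Y(C,s)S_\tau^{-1})\|\le1-\min\{c,1\}s+\kappa_\tau\,o(s).
\end{equation}

First choose a continuous function $C(\tau)$ on $(0,1]$, so large that
$$\kappa_\tau\|Y(C(\tau),0)-Y_\infty\|\le\tau.$$
Then choose a continuous function $s(\tau)>0$, so small that the right side of (\ref{gain}) is less than $1$ and
$$\kappa_\tau\|Y(C(\tau),s(\tau))-Y(C(\tau),0)\|\le\tau.$$
Both choices are possible, because on each compact subinterval of $(0,1]$ all sufficiently large $C$, and then all sufficiently small $s$, will do.

The path $x_\tau=S_\tau Y(C(\tau),s(\tau))S_\tau^{-1}$ satisfies $\|p(x_\tau)\|<1$. By Lemma \ref{degeneration},
$$\lim_{\tau\to0}x_\tau=\lim_{\tau\to0}S_\tau Y_\infty S_\tau^{-1}=t\oplus\bigoplus_\lambda1_\HH\otimes\pi_\lambda(t).$$
By (F4) this limit is unitarily equivalent to $t$. Transporting the path to $Q(\HH)$ completes the proof. \qed

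\section{Olsen's first question}

\begin{theorem}\label{main}
Let $T\in\BH$ and let $p_1,\dots,p_n$ be polynomials. Suppose that $r_e(p_i(T))<\|p_i(T)\|_e$ for $2\le i\le n$; no condition is imposed on $p_1$. Then there is a compact operator $K$ such that
$$\|p_i(T+K)\|=\|p_i(T)\|_e,\qquad i=1,\dots,n.$$
\end{theorem}

One more lemma takes care of $p_2,\dots,p_n$.

\begin{lemma}\label{several}
Let $x_\tau$ be a path in $Q(\HH)$ with $\|p_1(x_\tau)\|<1$ for $\tau>0$. Suppose that $r(p_i(x_0))<1=\|p_i(x_0)\|$ for $2\le i\le n$. Then there is a path $x'_\tau$, defined for small $\tau\ge0$, with $x_0'=x_0$ and $\|p_i(x'_\tau)\|<1$ for all $i$ and all $\tau>0$.
\end{lemma}

\begin{proof}
We may assume $n\ge2$. Put $a_i=p_i(x_\tau)$. There is $N$ such that $\|a_i^N\|\le1/2$ for $i\ge2$ and all small $\tau$. So the series
$$Y_\tau=\sum_{j_2,\dots,j_n\ge0}(a_2^{j_2}\cdots a_n^{j_n})^*(a_2^{j_2}\cdots a_n^{j_n})$$
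converges uniformly for small $\tau$. Since the $a_i$ commute, we have $a_1^*Y_\tau a_1\le\|a_1\|^2Y_\tau$, and $Y_\tau-a_i^*Y_\tau a_i\ge1$ for $i\ge2$. Put
$$\epsilon_\tau=\tau+\max_{i\ge2}\big|\|a_i\|^2-1\big|,\qquad Z_\tau=1+\epsilon_\tau Y_\tau.$$
Then $Z_0=1$ and $a_1^*Z_\tau a_1\le\|a_1\|^2Z_\tau$. Also $Z_\tau-a_i^*Z_\tau a_i\ge\tau$ for $i\ge2$. So we can take $x'_\tau=Z_\tau^{1/2}x_\tau Z_\tau^{-1/2}$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}}. A constant polynomial imposes no condition on $K$, so we may assume that $p_1$ is not constant.

Suppose first that $p_1(T)$ is compact. Apply (F3) to the minimal polynomial of $\dot T$. This gives a compact perturbation $T'$ of $T$ with $p_1(T')=0$ and with the same spectrum as $\dot T$. Then $r(p_i(T'))<\|p_i(T)\|_e$ for $i\ge2$. Applying (F1) to these operators, we obtain $W$ such that $T+K=WT'W^{-1}$ has the required properties.

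Otherwise, rescale the polynomials so that $\|p_i(T)\|_e=1$ for all $i$. Theorem \ref{deform} and Lemma \ref{several} give a path starting at $\dot T$ to which Theorem \ref{lift} applies. Hence $\|p_i(T+K)\|\le1$ for some compact $K$ and all $i$. The reverse inequalities hold for every compact $K$. \qed

\begin{cor}
For every $T\in\BH$ and every polynomial $p$ there is a compact operator $K$ with $\|p(T+K)\|=\|p(T)\|_e$.
\end{cor}

\section{Olsen's second question}

In this section
$$p_1(z)=z^3,\qquad p_2(z)=z^3+\tfrac12z(z^3-1),\qquad\ell(z)=\log(1+z/2).$$
Note that $1-p_2(z)=(1-z^3)(1+z/2)$.

\begin{theorem}\label{counter}
There is a Toeplitz operator $T$ with a continuous $3\times3$ matrix symbol such that $\|p_1(T)\|_e=\|p_2(T)\|_e=1$, while
$$\max\{\|p_1(T+K)\|,\ \|p_2(T+K)\|\}>1$$
for every compact operator $K$.
\end{theorem}

The proof rests on a restriction that the two norm inequalities impose away from the kernel of $1-S^3$.

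\begin{lemma}\label{log}
Let $S$ be an operator such that $\|p_1(S)\|\le1$, $\|p_2(S)\|\le1$ and $1-S^3$ is injective. Then $\|\im\ell(S)\|\le\pi$.
\end{lemma}

\begin{proof}
We have $r(S)\le1$, so $\ell(S)$ is defined. For $0\le\theta\le1$ put $b_\theta=(1-S^3)(1+\theta S/2)$. Then
$$1-b_\theta=(1-\theta)p_1(S)+\theta p_2(S)$$
is a contraction. It has no nonzero fixed vectors, so neither has its adjoint, and $b_\theta$ has dense range. Since $\|\epsilon(b_\theta+\epsilon)^{-1}\|\le1$ for $\epsilon>0$, it follows that $b_\theta(b_\theta+\epsilon)^{-1}\to1$ boundedly and strongly as $\epsilon\downarrow0$. By dominated convergence,
\begin{align*}
\log(b_1+\epsilon)-\log(b_0+\epsilon)&=\int_0^1\frac S2\Big(1+\frac{\theta S}2\Big)^{-1}b_\theta(b_\theta+\epsilon)^{-1}\,d\theta\\
&\longrightarrow\int_0^1\frac S2\Big(1+\frac{\theta S}2\Big)^{-1}d\theta=\ell(S)
\end{align*}
strongly. On the closed unit disc we have $|\im\log(1+\epsilon-w)|\le\pi/2$. A unitary dilation of $1-b_j$ therefore gives $\|\im\log(b_j+\epsilon)\|\le\pi/2$ for $j=0,1$. The resulting bound $\pi$ for the difference passes to the weak limit.
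\end{proof}

\noindent{\it Proof of Theorem \ref{counter}}. Let $\zeta=e^{2\pi i/3}$. Choose continuous functions $\varrho:\T\to[\frac12,1]$ and $c:\T\to[\frac14,\infty)$ such that $\varrho$ is not identically $1$, $c=\frac14$ wherever $\varrho<1$, and at some point $w_0$
\begin{equation}\label{large}
\varrho(w_0)=1,\qquad c(w_0)\,\frac{|\ell(1)-\ell(\zeta)|}{2|1-\zeta|}>\pi.
\end{equation}
Define $f\in C(\T,M_3)$ by
$$f(w)=\begin{pmatrix}\varrho(w)&c(w)&c(w)w\\0&\zeta\varrho(w)&c(w)\\0&0&\zeta^2\varrho(w)\end{pmatrix}.$$
By the Cayley--Hamilton theorem $f^3=\varrho^3$, so
$$p_1(f)=\varrho^3,\qquad p_2(f)=\varrho^3-\tfrac12(1-\varrho^3)f.$$
Where $\varrho=1$, both matrices equal $1$. Where $\varrho<1$, we have $\|f(w)\|\le2$, and both are contractions. Thus $\|p_1(f)\|=\|p_2(f)\|=1$. The left side of the inequality in (\ref{large}) is the modulus of the $(1,2)$ entry of $\im\ell(f(w_0))$. Hence
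\begin{equation}\label{imlarge}
\|\im\ell(f)\|>\pi.
\end{equation}

Next we check that $C^*(1,f)=C(\T,M_3)$. This algebra contains $\varrho=(f^3)^{1/3}$, and hence the Riesz idempotents of $\varrho^{-1}f$ for the sets $\{1\}$ and $\{1,\zeta\}$. Their range projections are the matrix units $E_{11}$ and $E_{11}+E_{22}$. So the algebra contains $cE_{12}$, $cE_{23}$ and $cwE_{13}$. As $c$ is positive and invertible, it contains $E_{12}$, $E_{23}$ and $wE_{13}$, and these generate $C(\T,M_3)$.

Let $\HH=H^2\otimes\C^3$ and let $T$ be the Toeplitz operator with symbol $f$. Sending a symbol to the class of its Toeplitz operator defines an injective $*$-homomorphism $\iota:C(\T,M_3)\to Q(\HH)$. So $\|p_1(T)\|_e=\|p_2(T)\|_e=1$. For $U=\diag(w,1,1)$, the element $\iota(U)$ has Fredholm index $-1$.

Suppose that $S=T+K$ satisfies $\|p_1(S)\|\le1$ and $\|p_2(S)\|\le1$, with $K$ compact. Since $S^3$ is a contraction,
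$$\ker(1-S^3)=\ker(1-S^{*3}).$$
This subspace is invariant under both $S$ and $S^*$, so the projection $P$ onto it commutes with $S$. Then $\dot P$ commutes with $C^*(1,\dot T)$, which is the range of $\iota$. Thus $\iota$ is the sum of the two $*$-homomorphisms
$$\iota_1=\dot P\,\iota(\cdot),\qquad\iota_2=(1-\dot P)\,\iota(\cdot).$$

Neither of them is injective. Indeed, $\iota_1$ kills the nonzero element $1-f^3$. By Lemma \ref{log}, applied to the restriction of $S$ to $(1-P)\HH$, we have $\|\iota_2(\im\ell(f))\|\le\pi$. By (\ref{imlarge}), $\iota_2$ is not isometric.

So each $\iota_j$ factors through $C(F_j,M_3)$ for a proper closed subset $F_j$ of $\T$. On $F_j$ the function $w$ has a continuous logarithm. Hence $\iota_j(U)$ is an exponential in the corresponding corner of $Q(\HH)$. Then $\iota(U)$ is an exponential in $Q(\HH)$ and has index $0$, a contradiction. \qed

\begin{cor}
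There is an operator $T$ such that no compact operator $K$ satisfies $\|p(T+K)\|=\|p(T)\|_e$ for all polynomials $p$. Moreover, the hypothesis of Theorem \ref{main} cannot be dropped for two of the polynomials.
\end{cor}

\end{document}
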